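# A global Hrushovski–Pillay theorem, and groups definable in p-adic and PAC fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every group definable in an algebraically bounded field has a finite-index subgroup with a definable finite-to-one map to an algebraic group that is a homomorphism up to a finite central error. No amenability or classification-theoretic hypothesis is needed. Over p-adic fields and perfect PAC fields we remove the error. In particular, every p-adic Nash group is a finite cover of an open subgroup of a p-adic algebraic group, which settles a problem of Pillay.

## 1. Introduction

"Definable" means definable with parameters in the field sort, without imaginaries. An infinite field $K$, possibly with extra structure, is *algebraically bounded* if in every elementary extension the model-theoretic algebraic closure over $K$ agrees with the field-theoretic one. Examples are real closed fields, henselian valued fields of characteristic $0$, algebraically closed valued fields [vdD], and perfect pseudo-algebraically closed (PAC) fields [CH].

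### Previous results

Hrushovski and Pillay [HP] showed that a group definable in $\mathbb R$ or $\mathbb Q_p$ is *locally* isomorphic to an algebraic group. For pseudofinite fields they obtained a virtual isogeny, and the same holds for bounded perfect PAC fields. Montenegro, Onshuus and Simon [MOS] obtained a finite-to-one homomorphism on a type-definable subgroup, assuming a suitable invariant ideal. Barriga [Ba] treated definably compact groups in real closed fields. These results leave three problems.

1. **p-adic groups.** Pillay [Pi3, Problem 2.2] asked whether the groups definable in $\mathbb Q_p$, that is, the p-adic Nash groups, are just the definable subgroups of algebraic groups. Johnson and Yao proved this up to finite index and finite kernel for abelian groups [JY1], and then for definably amenable groups [JY2, Corollary 5.15]. A general definable group is known to be linear modulo a virtually abelian normal subgroup [PYZ].

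2. **Unbounded PAC fields.** Chatzidakis and Ramsey [CR1] raised the classification of definable groups in $\omega$-free PAC fields. Bossut [Bo] obtained a partial result for these fields in characteristic $0$. Definable amenability is known for bounded perfect PAC fields, perfect Frobenius fields and certain ultraproducts [CR2].

3. **Valued fields of positive characteristic.** Gismatullin, Halupczok and Macpherson [GHM] classified the definably almost simple groups in algebraically closed valued fields of characteristic $p$, assuming that the group is linear.

### New results

**Theorem A.** *Let $G$ be a group definable in an algebraically bounded field $K$. There are a definable normal subgroup $G_1$ of finite index, a connected algebraic group $H$ over $K$ with $\dim H=\dim G$, a definable map $f:G_1\to H(K)$ with finite fibres, and a finite set $\Delta\subseteq Z(H)(K)$ such that*
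$$f(g)f(h)\in f(gh)\Delta\qquad\text{for all }g,h\in G_1 .$$

The basic example is the real interval $[0,1)$ under addition modulo $1$, with its inclusion in $\mathbb G_a$.

**Theorem B.** *Let $G$ be definable in a finite extension $K$ of $\mathbb Q_p$. There are an algebraic group $H$ over $K$ and a definable homomorphism $G\to H(K)$ with finite kernel and open image.*

The kernel cannot always be made trivial (Remark 6.2). So Pillay's statement fails literally, and a finite kernel is the only correction it needs.

**Theorem C.** *Let $G$ be definable in a perfect PAC field $K$, in the language of rings. Then $G$ is definably amenable. Moreover, there are an algebraic group $H$ over $K$ and a definable homomorphism $G\to H(K)$ with finite kernel whose image contains all $n$-th powers, for some $n\ge1$.*

The image may have infinite index, as the squares in $K^\times$ show. The non-amenable examples mentioned in the introduction of [CR2] come from graphs interpreted in imaginary sorts, so they do not conflict with Theorem C.

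**Theorem D.** *Let $G$ be an infinite non-abelian group definable in an algebraically bounded field $K$, with no proper infinite definable normal subgroup. Then $G/Z(G)$ embeds definably in some $\mathrm{GL}_n(K)$. If $K$ is an algebraically closed valued field of characteristic $p$, then $G/Z(G)$ is definably isomorphic to $H(K)$ for an almost simple algebraic group $H$.*

### Method

We follow the strategy of Blossier, Martin-Pizarro and Wagner [BMW, Theorem 3.1], which builds on [HP]. They name generic parameters, pass a group configuration to a stable reduct, and obtain a homomorphism from a stabiliser in $G\times H$.

They stabilise a complete type, and simplicity of the theory makes that stabiliser large. We stabilise a relation that is saturated under $H(K^{\rm alg})$. On generic elements, this stabiliser is determined by the field-theoretic type of four translates. That replaces the independence theorem, at the cost of the central error $\Delta$.

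## 2. Preliminaries

An algebraically bounded field $K$ is perfect and eliminates $\exists^\infty$. The dimension of a definable set equals that of its Zariski closure, and is definable in families [vdD, JYe].

Fix a sufficiently saturated $\mathbb K\succ K$. Put $\Omega=\mathbb K^{\rm alg}$ and $k=K^{\rm alg}$. For tuples in $\Omega$, write $\langle a\rangle=k(a)^{\rm alg}$, and write $a\sim b$ if $\langle a\rangle=\langle b\rangle$. Independence means algebraic independence. Loci are taken over $k$ unless stated otherwise.

Let $G$ be $K$-definable of dimension $d>0$. In Sections 2 and 3 we identify it with $G(\mathbb K)$. An element of $G$ is *generic* over a small set containing $K$ if it has transcendence degree $d$ over that set. Each of $x,y,xy$ is field-algebraic over $K$ and the other two. So if $y$ is generic over $B\cup\{g\}$, then so are $gy$ and $yg$.

If $K\prec M\prec\mathbb K$, then $\mathbb K/M$ is regular. Hence the points of transcendence degree $d$ in a $d$-dimensional $M$-definable set have only finitely many loci over $M^{\rm alg}$, and each locus is defined over $M$.

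**Fact 2.1.** *Let $x,y,z\in G$ be independent generics over $K$. There are a connected $d$-dimensional algebraic group $H$ over $k$ and $\xi,\eta,\zeta\in H(\Omega)$ with*
$$\xi\sim x,\quad \eta\sim y,\quad \zeta\sim z,\quad \xi\eta\sim xy,\quad \xi\zeta\sim xz .$$

This is Hrushovski's group configuration theorem [Pi2, Theorem 5.4.5 and Remark 5.4.9], applied in the pure field $\Omega$ to $x,y,z,xy,xz,y^{-1}z$. That theorem allows extra parameters independent from the configuration. Their field-theoretic type over the configuration is finitely satisfiable in $k$, so they can be specialised into $k$.

The next lemma is standard, and holds over any algebraically closed base field.

**Lemma 2.2.** *Let $P$ be an algebraic group over $k$. If $a,b\in P(\Omega)$ and $a,b,ab$ are pairwise independent, then the loci of $a$ and $ab$ are cosets $Sa_0$ and $Sc_0$ of the same connected subgroup $S$.*

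*Proof.* The loci $A,B,C$ of $a,b,ab$ have equal dimension, and $AB\subseteq C$. So $a_0B=C$ for every $a_0\in A(k)$, and $Aa_0^{-1}$ lies in the left stabiliser of $C$. This stabiliser has dimension at most $\dim C$, so its identity component is $S=Aa_0^{-1}$. By dimension, $C=Sc_0$ for $c_0\in C(k)$. ∎

Call a connected subgroup of $H\times H'$ an *isogeny* if both projections are surjective with finite kernel. In Lemma 2.2, if $P=H\times H'$ with connected factors and the coordinates of $a$ are interalgebraic generics, then $S$ is an isogeny. The two coordinates of any point in a $k$-coset of an isogeny are interalgebraic.

## 3. Proof of Theorem A

The case of finite $G$ is trivial, so assume $d>0$.

### Step 1. Charts

Fix independent generics $x_0,y_0$ over $K$. By Fact 2.1, choose $H$ and $\xi_0,\eta_0\in H(\Omega)$ with $\xi_0\sim x_0$, $\eta_0\sim y_0$ and $\xi_0\eta_0\sim x_0y_0$. Put $A=K\cup\{x_0,y_0\}$. For $y$ generic over $A$, define
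$$\Phi(y)=\{\eta\in H(\Omega):\ \eta\sim y,\ \ \xi_0\eta\sim x_0y\}.$$

**Lemma 3.1.**

(a) *$\Phi(y)$ is a single coset $\eta H(k)$.*

(b) *If $y,z$ are independent generics over $A$, $\eta\in\Phi(y)$ and $\zeta\in\Phi(z)$, then $\eta^{-1}\zeta\sim y^{-1}z$.*

*Proof.* (a) Apply Fact 2.1 to $x_0,y_0,y$, obtaining $H',\xi',\eta',\zeta'$. By Lemma 2.2 applied to $(\xi_0,\xi')$ and $(\eta_0,\eta')$, the locus of $(\xi_0,\xi')$ is a coset of an isogeny. Write it as $a_0S'$, and choose $\eta$ with $(\eta,\zeta')\in S'$. Then $\eta\sim\zeta'\sim y$. Also $(\xi_0\eta,\xi'\zeta')\in a_0S'$, so $\xi_0\eta\sim\xi'\zeta'\sim x_0y$. Thus $\eta H(k)\subseteq\Phi(y)$.

If also $\eta_1\in\Phi(y)$, apply Lemma 2.2 to $(\xi_0,\xi_0)$ and $(\eta,\eta_1)$. The locus of $(\xi_0\eta,\xi_0\eta_1)$ is a right coset of the diagonal. So $\eta^{-1}\eta_1\in H(k)$.

(b) Put $u=y^{-1}z$. The elements $u,y,x_0y$ are independent over $k$. Therefore the coordinates of $\eta^{-1}\zeta=(\xi_0\eta)^{-1}(\xi_0\zeta)$ lie in
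$$\langle u,y\rangle\cap\langle u,x_0y\rangle=\langle u\rangle .$$
Since $\eta^{-1}\zeta$ is generic in $H$, it is interalgebraic with $u$. ∎

### Step 2. The stabiliser

Let $\Gamma$ be the set of $(g,\gamma)\in G\times H(\Omega)$ such that
$$\gamma\,\Phi(y)=\Phi(gy)$$
for all $y$ generic over some small set containing $A\cup\{g\}$. This is a subgroup. Let $G_1$ be its projection to $G$, let $\Gamma_g$ be its fibre over $g$, and put $Z=Z(H)(k)$.

**Lemma 3.2.** *If $(g,\gamma)\in\Gamma$, then $g\sim\gamma$. Moreover $\Gamma_1=Z$.*

*Proof.* Take $y$ sufficiently generic, in particular independent from $(g,\gamma)$, and take $\eta\in\Phi(y)$. From $\eta\sim y$ and $\gamma\eta\sim gy$ we get $\langle g,y\rangle=\langle\gamma,y\rangle$. Independence gives $g\sim\gamma$.

If $g=1$, then $\gamma$ and $\eta^{-1}\gamma\eta$ both lie in $H(k)$. As $\eta$ is generic, the map $u\mapsto u^{-1}\gamma u$ is constant, so $\gamma\in Z$. Conversely $Z\subseteq\Gamma_1$ by Lemma 3.1(a). ∎

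**Lemma 3.3.** *Let $g$ be generic over $A$ and $\gamma\in\Phi(g)$. There is an isogeny $S(g,\gamma)\le H\times H$ over $k$ such that the locus of $(\eta,\gamma^{-1}\theta)$ is a right coset of $S(g,\gamma)$ whenever $y$ is generic over $Ag$, $\eta\in\Phi(y)$ and $\theta\in\Phi(gy)$. Furthermore:*

(a) *If $S(g,\gamma)=S(g',\gamma')$, then $g'g^{-1}\in G_1$.*

(b) *$\Gamma_g=\{\gamma\in\Phi(g): S(g,\gamma)\text{ is the diagonal}\}$.*

*Proof.* By Lemma 3.1(b), $\gamma^{-1}\theta\sim y$. Take $z$ generic over $Agy$, and take $\zeta\in\Phi(z)$ and $\omega\in\Phi(gz)$. Consider
$$(\eta,\gamma^{-1}\theta)\cdot(\eta^{-1}\zeta,\theta^{-1}\omega)=(\zeta,\gamma^{-1}\omega).$$
By Lemma 3.1(b), the three terms are interalgebraic with $y$, $y^{-1}z$ and $z$. By Lemma 2.2, the loci of the first and last terms are right cosets of the same isogeny. Any two choices of $(y,\eta,\theta)$ can be compared with a common $(z,\zeta,\omega)$. So $S(g,\gamma)$ is well defined.

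(a) Call the common isogeny $S$. Take $y$ generic over $Agg'$. Take $\eta\in\Phi(y)$, $\eta_1\in\gamma^{-1}\Phi(gy)$ and $\eta_2\in\gamma'^{-1}\Phi(g'y)$. Since $S$ projects onto the first factor, there are $e_1,e_2\in H(k)$ with $(\eta,\eta_ie_i)\in S$. The group $S\cap(1\times H)$ is finite, so $\eta_1^{-1}\eta_2\in H(k)$. Hence $\gamma^{-1}\Phi(gy)=\gamma'^{-1}\Phi(g'y)$. This says that $(g'g^{-1},\gamma'\gamma^{-1})\in\Gamma$.

(b) Let $\gamma\in\Gamma_g$ and $\gamma_0\in\Phi(g)$. For sufficiently generic $y$ and $\eta\in\Phi(y)$, we have $\gamma_0^{-1}\gamma\eta\sim y$. So $\gamma_0^{-1}\gamma$ has coordinates in $\langle y\rangle\cap\langle g\rangle=k$. Thus $\Gamma_g\subseteq\Phi(g)$. For $\gamma\in\Phi(g)$, the group $S(g,\gamma)$ is the diagonal exactly when $\gamma^{-1}\theta\in\eta H(k)$, that is, when $\gamma\Phi(y)=\Phi(gy)$. ∎

### Step 3. Finite index and definability

Fix $y_1$ generic over $A$, and a small model $M$ containing $A$ and $y_1$. For $g\in G$ put
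$$\hat g=(g,\ x_0g,\ gy_1,\ x_0gy_1).$$

**Lemma 3.4.** *Let $g,g'$ be generic over $M$. Suppose a field automorphism $\sigma$ of $\Omega$ over $M^{\rm alg}$ sends $\hat g$ to $\hat g'$. Then $G_1g=G_1g'$ and $\sigma(\Gamma_g)=\Gamma_{g'}$.*

*Proof.* By the definition of $\Phi$, the map $\sigma$ sends $\Phi(g)$ to $\Phi(g')$ and $\Phi(gy_1)$ to $\Phi(g'y_1)$. It fixes $\Phi(y_1)$ pointwise. By symmetry of independence, $y_1$ is generic over $Ag$ and over $Ag'$. Using $y=y_1$ in Lemma 3.3 gives $S(g',\sigma\gamma)=S(g,\gamma)$. Now apply parts (a) and (b). ∎

Let $W_1,\dots,W_m$ be the loci over $M^{\rm alg}$ of the tuples $\hat g$, for $g$ generic over $M$. By Lemma 3.4, the generics over $M$ lie in at most $m$ right cosets of $G_1$. Any finite subset of $G$ has a right translate consisting of generics. Hence $[G:G_1]\le m$.

In particular $G_1$ contains generics over every small set, since two of any $m+1$ independent generics lie in the same coset.

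Let $J$ be the set of those $j$ for which the generics $g$ with $\hat g\in W_j$ lie in $G_1$. The $M$-definable set $D=\{g:\hat g\in\bigcup_{j\in J}W_j\}$ has the same generics over $M$ as $G_1$. Consequently
$$G_1=\{g\in G:\dim(gD\cap D)=d\}.$$
Indeed, both conditions say that $h,g^{-1}h\in G_1$ for some $h$ generic over $Mg$. So $G_1$ is $M$-definable.

### Step 4. Rationality

For each $j\in J$, choose a generic $g_j$ with $\hat g_j\in W_j$, and choose $\gamma_j\in\Gamma_{g_j}$. By Lemmas 3.2 and 3.4, $\sigma\mapsto\gamma_j^{-1}\sigma(\gamma_j)$ is a homomorphism
$$\operatorname{Aut}(\Omega/M^{\rm alg}(\hat g_j))\longrightarrow Z$$
with finite image. These images generate a finite subgroup $F\le Z$. Put $\bar H=H/F$, and say that $u\in\bar H(\Omega)$ *lifts* $g$ if $u\in\Gamma_g/F$.

The image of $\gamma_j$ in $\bar H$ is rational over the perfect closure of $M^{\rm alg}(\hat g_j)$. So it equals $r_j(\hat g_j)$, where the coordinates of $r_j$ are rational functions, or $p$-power roots of rational functions in characteristic $p$. By Lemma 3.4, $r_j(\hat g)$ lifts $g$ for every generic $g$ with $\hat g\in W_j$.

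Choose a finite extension $L/M$ over which $\bar H$ and all the $r_j$ are defined. The field $\mathbb KL=\mathbb K\otimes_ML$ is perfect. Let $H_1$ be the Weil restriction of $\bar H$ from $L$ to $M$. The $r_j$ give an $M$-definable partial map
$$f_0:G_1\dashrightarrow \bar H(\mathbb KL)=H_1(\mathbb K)$$
such that $f_0(g)$ is defined and lifts $g$ for every generic $g\in G_1$ over $M$.

Two lifts of the same element in $H_1(\mathbb K)$ differ by an element of $C=(Z/F)\cap\bar H(\mathbb KL)$. Since $M^{\rm alg}\cap\mathbb KL=L$, the group $C$ is contained in $H_1(M)$. It is small, and central in $H_1$.

### Step 5. Extension to all elements

For independent generics $g,h\in G_1$ over $M$, we have $f_0(g)f_0(h)\in f_0(gh)C$. Such pairs form a type-definable set. By compactness, a finite subset $\Delta_0\subseteq C$ suffices.

Let $U$ be the set of $g\in\operatorname{dom}f_0$ such that $f_0(g)f_0(h)\in f_0(gh)\Delta_0$ for all $h\in G_1$ outside a set of dimension less than $d$. Then $U$ is $M$-definable and contains every generic of $G_1$. For $g\in U$, taking $h$ generic over $Mg$ shows that $f_0(g)$ lifts $g$.

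Choose independent generics $h_0,\dots,h_d\in G_1$ over $M$. For any $g\in G_1$, some $h_i$ is generic over $Mg$. Otherwise the transcendence degree of $g$ would drop $d+1$ times as the $h_i$ are adjoined. Define
$$f(g)=f_0(gh_i)f_0(h_i)^{-1},\qquad\text{where $i$ is least with }gh_i\in U .$$
Then $f$ is definable, and $f(g)$ lifts $g$ for all $g\in G_1$.

The definable function $f(gh)^{-1}f(g)f(h)$ takes values in the small set $C$. By saturation its image $\Delta$ is finite. The fibres of $f$ are small by Lemma 3.2, so they are also finite, of bounded size.

### Step 6. Dimension and descent

Enlarge $M$ so that $f$ is $M$-definable, and take loci over $M^{\rm alg}$. Let $g,h\in G_1$ be independent generics. By Lemma 2.2, the loci of $f(g)$ and $f(g)f(h)$ are $Sa_0$ and $Sc_0$, with $S$ connected of dimension $d$. The locus of $f(gh)$ is then also a right coset of $S$.

Since $(g,gh)$ is an arbitrary pair of independent generics, $S$ is the same for all generics. It is defined over $M$, because the loci are. The locus of $f(h)$ is $a_0^{-1}Sc_0$, so $a_0$ normalises $S$.

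Every element of $G_1$ is a product of two generics. Hence $f(G_1)$ lies in finitely many cosets of $S$ in its normaliser. With $\Lambda$ the group generated by $\Delta$, it follows that $f^{-1}(S\Lambda)$ is a definable subgroup of finite index. Its image meets finitely many cosets $S\lambda$ with $\lambda\in\Lambda$. On the preimage of each of them, replace $f$ by $f\lambda^{-1}$. The new map takes values in $S$, and still has finite fibres and finite central error. Finally, pass to the normal core of its domain.

This proves Theorem A over $\mathbb K$. The group $S$ and the finite central set spread out to a family of connected algebraic groups with central sections over a $K$-variety. Given that family and the formulas used, the conclusion is a first-order condition on the parameters. Since $K\prec\mathbb K$, it holds over $K$. ∎

## 4. Proof of Theorem D

Take $f$ as in Theorem A. Its image is Zariski dense in $H$. The group $H/Z(H)$ is affine by Rosenlicht's theorem. So $f$ induces a definable homomorphism $G_1\to\mathrm{GL}_n(K)$ with kernel
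$$N=\{g\in G_1:f(g)\in Z(H)\}.$$

**Lemma 4.1.** *The set $\{[g,h]:g\in N,\ h\in G_1\}$ is finite, the group $[N,N]$ is finite, and $Z(G_1)\le N$.*

*Proof.* If $g\in N$, then $f(g)$ and $f(h)$ commute. From $gh=hg[g,h]$ we get $f([g,h])\in\Delta\Delta\Delta^{-1}$. As $f$ has finite fibres, the first claim follows. The second follows from Schur's theorem that a group with finitely many commutators has finite derived subgroup.

If $g\in Z(G_1)$, then $u\mapsto[f(g),u]$ takes finitely many values on a dense subset of the connected group $H$. So it is constant, and $g\in N$. ∎

Under the hypotheses of Theorem D, $G$ has no proper definable subgroup of finite index. So $G_1=G$, and every element with a finite conjugacy class is central. Lemma 4.1 gives $N=Z(G)$, which proves the first assertion.

The centre is finite. The quotient $G/Z(G)$ is non-abelian, since otherwise all conjugacy classes of $G$ would be finite. It is definably simple, since finite normal subgroups of $G$ are central. Part (ii) of the main theorem of [GHM] is the second assertion of Theorem D for subgroups of $\mathrm{SL}_{n+1}(K)$. Applying it to $G/Z(G)$ finishes the proof. ∎

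## 5. Removing the error

Take $f$ as in Theorem A, and let $\Lambda$ be the group generated by $\Delta$. After dividing $H$ by the finite torsion subgroup of $\Lambda$, we may identify $\Lambda$ with $\mathbb Z^r$. The equation $f(g)f(h)=f(gh)c(g,h)$ defines a map $c:G_1^2\to\mathbb Z^r$ with finite image and definable fibres. It satisfies
$$c(g,h)+c(gh,x)=c(h,x)+c(g,hx).\tag{1}$$
We call such a map a *definable cocycle*. A *primitive* of $c$ is a function $\beta:G_1\to\mathbb R^r$ with $c(g,h)=\beta(g)+\beta(h)-\beta(gh)$.

**Lemma 5.1.**

(a) *A bounded primitive is a uniform limit of functions with finite image and definable fibres.*

(b) *If $c$ has a primitive with finite image, then $G$ has a definable homomorphism with finite kernel and Zariski dense image into an algebraic group over $K$.*

*Proof.* (a) Put $\beta_m(g)=\frac1m\sum_{i=1}^mc(g,g^i)$. The sum telescopes, giving $\|\beta-\beta_m\|_\infty\le2\|\beta\|_\infty/m$.

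(b) By (a), the fibres of $\beta$ are definable. The map $\beta \bmod\mathbb Z^r$ is a homomorphism with finite image. Let $G_2$ be the normal core in $G$ of its kernel. On $G_2$ we have $\beta(g)\in\Lambda$, and $g\mapsto f(g)\beta(g)^{-1}$ is a definable homomorphism with finite kernel.

Combine it with the usual embedding $G\to G_2\wr(G/G_2)$. This maps $G$ definably, with finite kernel, into the algebraic group $H\wr(G/G_2)$. Take the Zariski closure of the image. ∎

## 6. Proof of Theorem B

A finite extension of $\mathbb Q_p$ is definable in $\mathbb Q_p$. A Zariski dense definable subgroup of a p-adic algebraic group has interior, so it is open. By Lemma 5.1, it therefore suffices to prove the following.

**Proposition 6.1.** *Every definable cocycle $c:G^2\to\mathbb Z$ on a group definable in $\mathbb Q_p$ has a primitive with finite image.*

We use these known results.

- **(P1)** $G$ is a p-adic Lie group with a finite definable atlas [Pi1]. Definable sets are Borel, and definable homomorphisms are continuous.
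- **(P2)** Let $S$ be a $\mathbb Q_p$-simple adjoint group with $S(\mathbb Q_p)$ non-compact. The image $S^+$ of the $\mathbb Q_p$-points of its simply connected cover is abstractly simple, and is open of finite index in $S(\mathbb Q_p)$. Every proper open subgroup of $S^+$ is compact [Ma, Chapter I; Pr].
- **(P3)** Continuous bounded cohomology $H^2_{cb}(-,\mathbb R)$ is unchanged on dividing by a closed amenable normal subgroup. Restriction to an open subgroup of finite index is injective [Mo1].
- **(P4)** $H^2_{cb}(S(\mathbb Q_p),\mathbb R)=0$ for every algebraic group $S$ over $\mathbb Q_p$ [Mo2, Theorem A].
- **(P5)** $G^{00}=G^0$ for groups definable over $\mathbb Q_p$ [JY2]. That is, in a saturated extension, the quotient by the smallest type-definable subgroup of bounded index is profinite.

*Proof.* **First, $H^2_{cb}(G,\mathbb R)=0$.** We use a decomposition similar to that of [PYZ]. Apply Theorem A to $G$. Let $S=\prod_iS_i$ be the adjoint semisimple quotient of $H$, with $\mathbb Q_p$-simple factors $S_i$. Then $f$ induces a definable homomorphism $\pi:G_1\to S(\mathbb Q_p)$ with open image $U$. Its kernel is amenable, because $\ker\pi/N$ is solvable and $[N,N]$ is finite.

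Let $I$ be the set of $i$ for which the projection $U_i$ of $U$ is non-compact. For $i\in I$, (P2) gives $U_i\supseteq S_i^+$. The nontrivial group $U\cap S_i^+$ is normalised by $U_i$, so it equals $S_i^+$. Hence $Q=\prod_{i\in I}S_i^+$ is contained in $U$.

Let $G_2$ be the preimage of $Q$ under $G_1\to\prod_{i\in I}S_i(\mathbb Q_p)$. It is open of finite index in $G$. The map $G_2\to Q$ is a continuous surjection, hence open. Its kernel is an extension of a compact group by $\ker\pi$, so it is amenable. Finally, $Q$ is the quotient of the $\mathbb Q_p$-points of an algebraic group by a finite subgroup. The claim follows from (P3) and (P4).

**Second, $c$ has a bounded primitive.** The function $C(g_0,g_1,g_2)=c(g_0^{-1}g_1,g_1^{-1}g_2)$ is a bounded, Borel, left-invariant homogeneous cocycle. Fix a compact open subgroup $O$ with its Haar probability measure, and set
$$C'(g_0,g_1,g_2)=\int_{O^3}C(g_0o_0,g_1o_1,g_2o_2),$$
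$$P(g,h)=\int_{O^2}\bigl(C(g,go,ho')-C(g,h,ho')\bigr).$$
Write $g_i'=g_io_i$. Take the alternating sum of the cocycle identities for $(g_0,g_0',g_1',g_2')$, $(g_0,g_1,g_1',g_2')$ and $(g_0,g_1,g_2,g_2')$, and integrate. This gives $C'-C=dP$ everywhere.

The cocycle $C'$ is locally constant, so $C'=dB$ for a bounded invariant cochain $B$. Then $\beta(g)=(B-P)(1,g)$ is a bounded primitive of $c$.

**Third, $\beta$ has finite image.** The definable functions $\beta_m$ of Lemma 5.1 extend to $G(\mathbb K)$. There they still converge uniformly to a primitive of $c$. Reducing modulo $\mathbb Z$ gives a homomorphism $G(\mathbb K)\to\mathbb R/\mathbb Z$ under which preimages of closed sets are type-definable. It therefore factors continuously through $G(\mathbb K)/G^{00}$.

By (P5) this quotient is profinite, so its image in $\mathbb R/\mathbb Z$ is finite. As $\beta$ is bounded, $\beta$ has finite image. ∎

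**Remark 6.2.** The finite kernel in Theorem B is necessary. Let $\pi:G\to\mathrm{SL}_2(\mathbb Q_p)$ be the metaplectic double cover. It is definable, because Kubota's cocycle [Ku] is a Hilbert symbol of definable functions. The extension does not split, so $G$ has no proper subgroup of finite index.

Let $j:G\to H(\mathbb Q_p)$ be any definable homomorphism. The Zariski closure of $(j,\pi)(G)$ is connected of dimension $3$. Since $\mathrm{SL}_2$ is simply connected, this closure projects isomorphically onto $\mathrm{SL}_2$. Thus $j$ kills $\ker\pi$.

## 7. Proof of Theorem C

Let $K$ be a perfect PAC field, let $\Sigma=\operatorname{Gal}(k/K)$, and let $H$ be a connected algebraic group over $K$. We use two standard facts.

- **(F1)** $\Sigma$ is projective [FJ, Theorem 11.6.2].
- **(F2)** Let $B,B'$ be subfields of $\mathbb K$. An isomorphism $B^{\rm alg}\to B'^{\rm alg}$ that commutes with $\operatorname{Gal}(\Omega/\mathbb K)$ restricts to an elementary map on $B$. This is a case of [FJ, Theorem 20.3.3].

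### Definable sets

A *level* is a finite Galois extension $E/K(H)$, together with a dense affine open $U\subseteq H$ over which the normalisation $W\to U$ in $E$ is étale. Put $\Pi=\operatorname{Gal}(E/K(H))$ and $L=E\cap k$. Then $W\to U$ is a $\Pi$-torsor.

Let $\operatorname{Sec}(E)$ be the set of continuous homomorphisms $s:\Sigma\to\Pi$ with $s(\sigma)|_L=\sigma|_L$. For such an $s$, let $U_s$ be the set of $a\in U(K)$ above which there is an $L$-algebra map $\varphi:\mathcal O(W)\to k$ with
$$\sigma\circ\varphi=\varphi\circ s(\sigma)\quad\text{for all }\sigma\in\Sigma .$$
These sets cover $U(K)$. The fibres of $W$ over the points of a given $U_s$ are isomorphic torsors.

Let $V_s$ be the $K$-form of $W\times_Lk$ defined by the action $s(\sigma)\otimes\sigma$. It is absolutely irreducible and étale over $U$, and $U_s$ is the image of $V_s(K)$. Since $K$ is PAC, each $U_s$ is Zariski dense.

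**Lemma 7.1.** *For every definable $X\subseteq H(K)$, there is a level at which each $U_s$ is contained in $X$ or disjoint from $X$.*

*Proof.* At each level, consider the relation "$a,a'\in U(\mathbb K)$ and the torsors $W_a,W_{a'}$ are isomorphic". It is $K$-definable.

Suppose it holds at all levels. Then $a,a'$ are generic in $H$ over $K$. The inverse limit of the finite nonempty sets of torsor isomorphisms is nonempty. An element of it gives a $K$-isomorphism $K(a)^{\rm alg}\to K(a')^{\rm alg}$ that sends $a$ to $a'$ and commutes with $\operatorname{Gal}(\Omega/\mathbb K)$. By (F2), $a$ and $a'$ have the same type over $K$.

The levels form a directed system. By compactness, the relation at a single level already implies $a\in X\Leftrightarrow a'\in X$. ∎

At such a level put $D_E(X)=\{s:U_s\subseteq X\}$. Because the $U_s$ are dense, this set is unchanged by shrinking $U$. It respects Boolean operations, and enlarging $E$ replaces it by its preimage under restriction.

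### An invariant measure

The next construction adapts the random lifting of Galois generators used in [CR1, CR2]. We allow infinitesimal values.

**Lemma 7.2.** *There is a left-invariant, finitely additive, non-negative measure $\mu$ on the definable subsets of $H(K)$, with values in an ultrapower of $\mathbb R$, that is positive on every Zariski dense set.*

*Proof.* Let $\mathcal F$ be the profinite completion of the free group on the set $\Sigma$, and let $e:\mathcal F\to\Sigma$ be the natural surjection. By (F1), $e$ has a continuous homomorphic section $\iota$.

Given $X$, choose a level as in Lemma 7.1, and a finite Galois extension $K'/K$ containing $L$. Choose uniformly at random a *function* $\tau:\operatorname{Gal}(K'/K)\to\Pi$ satisfying $\tau(\sigma)|_L=\sigma|_L$. View $\tau$ as a function on $\Sigma$, and extend it to a continuous homomorphism $\hat\tau:\mathcal F\to\Pi$. Then $\hat\tau\iota\in\operatorname{Sec}(E)$. Put
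$$\mu_{K'}(X)=\Pr\bigl(\hat\tau\iota\in D_E(X)\bigr).$$

A uniformly random $\tau$ at a higher level restricts to a uniformly random $\tau$ at a lower one. So any two levels give the same value once $K'$ is large. Let $\mu(X)$ be the class of $(\mu_{K'}(X))_{K'}$ modulo an ultrafilter containing all the sets $\{K':K'\supseteq K''\}$.

Additivity follows by working at a common level. A left translation by an element of $H(K)$ transports levels, the sets $D_E(X)$ and the random functions, while fixing $k$. So $\mu$ is invariant.

If $X$ is dense, choose $s\in D_E(X)$. For large $K'$, the map $s$ factors through $\operatorname{Gal}(K'/K)$. The choice $\tau=s$ gives $\hat\tau\iota=se\iota=s$. Hence $\mu_{K'}(X)>0$. ∎

### Products of dense sets

**Lemma 7.3.** *If $X\subseteq H(K)$ is definable and Zariski dense, there is $n\ge1$ such that $h^n\in XX^{-1}XX^{-1}$ for all $h\in H(K)$.*

*Proof.* By Lemma 7.1, there are an absolutely irreducible $V$ and an étale map $p:V\to H$ with $p(V(K))\subseteq X$. Consider the smooth map $V\times V\to H$ given by $(v,w)\mapsto p(v)p(w)^{-1}$. Taking the relative algebraic closure of $K(H)$ in $K(V\times V)$ factors it as
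$$V\times V\overset{m}{\dashrightarrow}Y\overset{\rho}{\longrightarrow}H .$$
Here $Y$ is absolutely irreducible, $\rho$ is generically finite, and the generic fibre of $m$ is geometrically integral. Shrink $Y$ so that all fibres of $m$ are geometrically integral. Since $K$ is PAC, $\rho(Y(K))\subseteq XX^{-1}$.

The group $H(k)$ acts by left translation on birational isomorphism classes of covers of $H_k$. We claim that the orbit of $\rho$ is finite. For $v$ in a dense open subset of $V(k)$, we have the identity of rational maps in $w$
$$p(v)^{-1}\rho(m(v,w))=p(w)^{-1}.$$
So $p(v)^{-1}\rho$ is an intermediate cover of the fixed separable cover $w\mapsto p(w)^{-1}$. There are only finitely many of these. Thus the covers $t\rho$, for $t$ in a dense open subset of $H(k)$, fall into finitely many classes. Every finite subset of $H(k)$ has a left translate inside that open set. This proves the claim.

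Hence there is $n_0\ge1$ such that, for every $h\in H(k)$, translation by $h^{n_0}$ lifts to a birational automorphism $\alpha$ of $Y_k$. The lifts form a coset $\alpha R$, where $R=\operatorname{Aut}(k(Y)/k(H))$ is finite and normalised by $\alpha$. Put $n_1=|\operatorname{Aut}R|\cdot|R|$. As $\alpha^{|\operatorname{Aut}R|}$ centralises $R$, all these lifts have the same $n_1$-th power.

If $h\in H(K)$, then $\Sigma$ permutes the lifts. So $\alpha^{n_1}$ is defined over $K$. Choose $y\in Y(K)$ in its domain. Then
$$h^{n_0n_1}=\rho(\alpha^{n_1}y)\,\rho(y)^{-1}\in XX^{-1}XX^{-1}.\qquad∎$$

### Conclusion of the proof

Take $f:G_1\to H(K)$ and $c$ as in Section 5.

**Amenability.** For definable $B\subseteq G_1$, put
$$\nu_0(B)=\int_{H(K)}|f^{-1}(u)\cap B|\,d\mu(u).$$
The integrand is definable and takes finitely many values. So $\nu_0$ is well defined and additive, and $\nu_0(G_1)>0$ by Lemma 7.2.

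Given $g\in G_1$, partition $B$ into finitely many definable pieces on each of which $f(gx)=tf(x)$ for a constant $t\in H(K)$. Invariance of $\mu$ gives $\nu_0(gB)=\nu_0(B)$. The standard part $\nu$ of $\nu_0/\nu_0(G_1)$ is therefore an invariant probability measure on the definable subsets of $G_1$. Averaging over cosets gives one on $G$.

**A bounded primitive.** Put $\beta(g)=\int c(g,x)\,d\nu(x)$. Integrating (1) shows that $\beta$ is a bounded primitive of $c$.

**Finite image.** Let $\tilde G=G_1\times\mathbb Z^r$, with
$$(g,\lambda)(h,\lambda')=(gh,\ \lambda+\lambda'+c(g,h)).$$
The maps $\pi(g,\lambda)=f(g)\lambda\in H(K)$ and $q(g,\lambda)=\beta(g)+\lambda\in\mathbb R^r$ are homomorphisms.

The subgroup $\Lambda_0=q(\ker\pi)$ is discrete. Indeed, a bound on $q(g,\lambda)$ leaves finitely many $\lambda$, and each equation $f(g)=\lambda^{-1}$ has finitely many solutions. Choose $\varepsilon>0$ so that the image in $\mathbb R^r/\Lambda_0$ of the closed ball of radius $2\varepsilon$ contains no nontrivial subgroup.

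By Lemma 5.1(a), there is a definable $B\subseteq G_1$ of full dimension on which $\beta$ varies by at most $\varepsilon$. Apply Lemma 7.3 to $f(B)$. For every $u\in\tilde G$, there are $b_1,\dots,b_4\in B\times\{0\}$ with
$$\pi(u^n)=\pi(b_1b_2^{-1}b_3b_4^{-1}).$$
So $nq(u)$ lies within $2\varepsilon$ of $\Lambda_0$. By the choice of $\varepsilon$, the subgroup $nq(\tilde G)$ is contained in $\Lambda_0$. Thus $\beta$ is bounded with values in the discrete group $\frac1n\Lambda_0$, and has finite image.

Lemma 5.1(b) now gives a definable homomorphism with finite kernel and Zariski dense image. Lemma 7.3, applied to the part of the image in the identity component, gives the assertion about powers. ∎
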